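\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The optimal endpoint Fefferman--Stein inequality]
{The $L\log\log L$ conjecture and the optimal endpoint Fefferman--Stein inequality for singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert transform maps $L^1(M_\Phi w)$ to $L^{1,\infty}(w)$, uniformly over all weights $w$, if and only if $\liminf_{t\to\infty}\Phi(t)/(t\log\log t)>0$. The positive part holds for every Calder\'on--Zygmund operator and proves a conjecture of Hyt\"onen and P\'erez. The same condition characterizes the dual Muckenhoupt--Wheeden estimate. Both estimates hold with a Marcinkiewicz maximal operator strictly smaller than $M_{L\log\log L}$, and this operator is optimal among all maximal operators built on rearrangement-invariant norms.
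\end{abstract}

\maketitle

\section{Introduction}

A weight is a nonnegative locally integrable function on $\R^d$. We write $w(F)=\int_Fw$ and $\av w_Q=w(Q)/|Q|$. Cubes have sides parallel to the axes. A Young function is a convex function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi(t)\to\infty$ as $t\to\infty$. Its maximal operator is
\[
M_\Phi w(x)=\sup_{Q\ni x}\ \inf\{\lambda>0:\av{\Phi(w/\lambda)}_Q\le1\}.
\]
Given a singular integral $T$, we ask for which $\Phi$ the inequality
\begin{equation}\label{primal}
w\{|Tf|>\lambda\}\le\frac C\lambda\int|f|\,M_\Phi w
\end{equation}
holds, and for which $\Phi$ the so-called dual inequality
\begin{equation}\label{dual}
w\{|Tf|>\lambda M_\Phi w\}\le\frac C\lambda\int|f|
\end{equation}
holds. Such inequalities are always required for all weights $w$, all $\lambda>0$ and all compactly supported $f\in L^1$. Put $\Psi(t)=t\log\log(e^e+t)$.

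\subsection{Previous results}
Fefferman and Stein \cite{FS} proved \eqref{primal} with $\Phi(t)=t$ and with the Hardy--Littlewood maximal operator $M$ in place of $T$. Muckenhoupt and Wheeden conjectured the same for the Hilbert transform $H$. This was disproved by Reguera and Thiele \cite{RT}, following Reguera's dyadic counterexample \cite{R}. P\'erez \cite{P} proved \eqref{primal} for $\Phi(t)=t\log^\varepsilon(e+t)$, and Hyt\"onen and P\'erez \cite{HP} conjectured that it holds for $\Phi=\Psi$. The best previous results are as follows.

\begin{itemize}
\item Domingo-Salazar, Lacey and Rey \cite{DLR} proved \eqref{primal} whenever
\begin{equation}\label{DLR}
\int_1^\infty\frac{\Phi^{-1}(t)}{t^2\log(e+t)}\,dt<\infty .
\end{equation}
This allows $\Phi(t)\approx t\log\log t\,(\log\log\log t)^{1+\varepsilon}$, but not $\Phi=\Psi$. Rahm \cite{Ra} proved a variant with entropy bumps; see Remark \ref{entropy}.
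\item Caldarelli, Lerner and Ombrosi \cite{CLO} proved that \eqref{primal} fails for $H$ whenever $\lim_{t\to\infty}\Phi(t)/\Psi(t)=0$.
\item The inequality \eqref{dual} was introduced by Lerner, Ombrosi and P\'erez \cite{LOP}. Rivera-R\'\i os \cite{RR} proved it under the hypothesis of \cite{DLR}. Os\k{e}kowski showed by a direct example that it fails for $H$ whenever $\lim_{t\to\infty}\Phi(t)/\Psi(t)=0$; see the account in \cite[Section 1]{RR}.
\end{itemize}
The case $\Phi=\Psi$ of both inequalities is listed as open in \cite{RR}. For the corresponding question on sparse operators, see also the remark after Proposition 5.6 in \cite{RdF}.

\subsection{New results}
A Calder\'on--Zygmund operator will mean an $L^2$-bounded operator whose kernel satisfies the usual size condition and a Dini smoothness condition in both variables. Its maximal truncation is denoted by $T_\sharp$. Our first theorem turns the main theorem of \cite{CLO} into a characterization.

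\begin{theorem}\label{thmA}
For a Young function $\Phi$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\displaystyle\liminf_{t\to\infty}\frac{\Phi(t)}{t\log\log t}>0$.
\item[(b)] The Hilbert transform satisfies \eqref{primal}.
\item[(c)] The Hilbert transform satisfies \eqref{dual}.
\item[(d)] In every dimension, every Calder\'on--Zygmund operator and its maximal truncation satisfy \eqref{primal} and \eqref{dual}.
\end{enumerate}
\end{theorem}

Thus the Hyt\"onen--P\'erez conjecture and its dual version are true, and \eqref{DLR} is not necessary. In the negative results, the limit can be replaced by a lower limit, and there are no further counterexamples.

The optimal maximal operator is smaller than $M_\Psi$. Set
\[
\ell(t)=\log\log(e^e/t),\qquad 0<t\le1.
\]
Then $\ell$ decreases, $\ell(1)=1$, and $t\ell(t)$ increases. Define
\[
\|w\|_{*,Q}=\sup_{F\subset Q,\ |F|>0}\frac{w(F)}{|Q|}\,\ell\Big(\frac{|F|}{|Q|}\Big),
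\qquad M_*w(x)=\sup_{Q\ni x}\|w\|_{*,Q}.
\]
The first expression is the normalized Marcinkiewicz norm with fundamental function $t\ell(t)$. It is monotone in $w$, and $\av w_Q\le\|w\|_{*,Q}$.

\begin{theorem}\label{thmB}
Let $T$ be a Calder\'on--Zygmund operator on $\R^d$, or its maximal truncation. There is $C=C(T,d)$ such that for every weight $w$, every compactly supported $f\in L^1$ and every $\lambda>0$,
\begin{align}
w\{|Tf|>\lambda\}&\le\frac C\lambda\int|f|\,M_*w,\label{B1}\\
w\{|Tf|>\lambda M_*w\}&\le\frac C\lambda\int|f|.\label{B2}
\end{align}
Moreover, there is a function $h\ge0$, depending on $f$, such that
\begin{equation}\label{B3}
|Tf|\le CM_*|f|+h\quad\text{a.e.},\qquad \|h\|_1\le C\|f\|_1 .
\end{equation}
\end{theorem}

To state the optimality, let $X$ be a rearrangement-invariant Banach function space on $(0,1)$ in the sense of \cite{BS}, with fundamental function $\varphi_X(t)=\|\one_{(0,t)}\|_X$. Let $\|w\|_{X,Q}$ be the $X$-norm of the decreasing rearrangement of $w|_Q$ with respect to $dx/|Q|$. Put
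\[
M_Xw(x)=\sup_{Q\ni x}\|w\|_{X,Q},\qquad
\kappa(X)=\sup_{0<t\le1}\frac{t\,\ell(t)}{\varphi_X(t)}\in(0,\infty].
\]
H\"older's inequality and the identity $\varphi_X(t)\varphi_{X'}(t)=t$ (see \cite[Chapter 2, Section 5]{BS}) give
\begin{equation}\label{holder}
\frac{w(F)}{|F|}\,\varphi_X\Big(\frac{|F|}{|Q|}\Big)\le\|w\|_{X,Q}\qquad(F\subset Q,\ |F|>0).
\end{equation}
Consequently
\begin{equation}\label{compare}
M_*w\le\kappa(X)\,M_Xw .
\end{equation}

\begin{theorem}\label{thmC}
Let $C_1(X),C_2(X)\in[0,\infty]$ be the best constants in \eqref{primal} and \eqref{dual} for $T=H$, with $M_X$ in place of $M_\Phi$. There are absolute constants $c,C>0$ such that, for every $X$,
\[
c\,\kappa(X)\le C_i(X)\le C\,\kappa(X),\qquad i=1,2 .
\]
The lower bound for $C_1(X)$ persists if $w$ and $|f|$ are required to be indicators of finite unions of intervals.
\end{theorem}

So if either inequality holds for $H$ with $M_X$, then $M_*w\lesssim M_Xw$ pointwise for every $w$, and that inequality is a consequence of Theorem \ref{thmB}.

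\subsection{Method}
As in \cite{DLR}, we pass to sparse operators, sort the cubes by the size $\av f_Q\approx4^{-j}$, and absorb part of the sum into the left side. In \cite{DLR} each $j$ is estimated separately. For $\Phi=\Psi$ level $j$ then costs $1/j$, and the sum diverges.

The new ingredient is Lemma \ref{structure}. It attaches a single integer $\mu$ to each stopping family of the weight. Apart from exceptional cubes, each level $j\le\mu$ costs only $1/\mu$, while the levels $j>\mu$ are summable or can be absorbed. The exceptional cubes are controlled by the orthogonality of martingale differences in $L^2(w)$.

The lower bounds use a truncated and symmetrized form of the Reguera--Thiele weight \cite{RT}. An explicit test function replaces the extrapolation arguments of \cite{RT,CLO}.

\section{Sparse families}

A family $\cS$ of cubes from one dyadic grid is \emph{$\eta$-sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\cS$, with $|E_Q|\ge\eta|Q|$. Put
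\[
A_\cS f=\sum_{Q\in\cS}\av f_Q\one_Q .
\]
We use the following theorem of Lacey \cite{La}; see also \cite{HRT}.

\begin{theorem}[Sparse domination]\label{sparse}
Let $T$ be a Calder\'on--Zygmund operator on $\R^d$, or its maximal truncation. For every compactly supported $f\in L^1$ there are $\eta_d$-sparse families $\cS_1,\dots,\cS_{3^d}$ such that $|Tf|\le C(T,d)\sum_iA_{\cS_i}|f|$ almost everywhere. Here $\eta_d>0$ depends only on $d$.
\end{theorem}

We also need an elementary packing estimate. Let $\cG$ be a finite $\eta$-sparse family and let $g\ge0$ satisfy $0<a\le\av g_Q\le b$ for all $Q\in\cG$. Then
\begin{equation}\label{pack}
\sum_{Q\in\cG}\int_Qg\le\frac b{\eta a}\int_{\bigcup\cG}g .
\end{equation}
Indeed, the left side is at most $b\sum_Q|Q|\le b\eta^{-1}|\bigcup\cG|$. The set $\bigcup\cG$ is the disjoint union of the maximal cubes of $\cG$, and each of these satisfies $|Q|\le a^{-1}\int_Qg$.

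\section{The structure of an arbitrary weight}\label{sec:structure}

In this section $w$ is a bounded integrable weight, and $\cS$ is a finite $\eta$-sparse family with $w(Q)>0$ for all $Q\in\cS$. Thus $0<\|w\|_{*,Q}<\infty$ for $Q\in\cS$.

\subsection{Stopping cubes}
For $Q\in\cS$, let $m(Q)$ be the least integer $m$ such that
\[
\|w\|_{*,R}\le e^m\qquad\text{for all }R\in\cS\text{ with }R\supseteq Q .
\]
If $Q\subseteq R$, then $m(Q)\ge m(R)$. Also
\begin{equation}\label{mQ}
\av w_Q\le\|w\|_{*,Q}\le e^{m(Q)}<e\,M_*w(x)\qquad(x\in Q).
\end{equation}
Let $\cP_m$ be the set of maximal cubes of $\{Q\in\cS:m(Q)=m\}$, and let $\cP=\bigcup_m\cP_m$. For $Q\in\cS$, let $\pi(Q)$ be the cube of $\cP_{m(Q)}$ containing $Q$. The cubes in each $\cP_m$ are disjoint. Summing a geometric series and using \eqref{mQ}, we get
\begin{equation}\label{geom}
\sum_{P\in\cP}e^{m(P)}\one_P\le\frac{e^2}{e-1}\,M_*w\le5M_*w .
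\end{equation}

\subsection{Two indices}
For $m\in\Z$ and integers $i\ge1$, put
\[
G_{m,i}=\{x:\ e^{m-e^i}<w(x)\le e^{m+e^i}\}.
\]
These sets increase with $i$. For fixed $x$ and $i$,
\begin{equation}\label{interval}
\{m\in\Z:x\in G_{m,i}\}\ \text{ consists of at most $3e^i$ consecutive integers.}
\end{equation}

We claim that for $Q\in\cS$ and $m=m(Q)$,
\begin{equation}\label{tail}
w(Q\setminus G_{m,i})\le\frac{2e^m}{i}\,|Q| .
\end{equation}
The part of $Q$ where $w\le e^{m-e^i}$ has $w$-measure at most $e^{m-e^i}|Q|\le e^m|Q|/i$. For $F=Q\cap\{w>e^{m+e^i}\}$, Chebyshev's inequality and \eqref{mQ} give $|F|\le e^{-e^i}|Q|$. If $|F|>0$, it follows that $\ell(|F|/|Q|)\ge i$, and so $w(F)\le\|w\|_{*,Q}|Q|/i\le e^m|Q|/i$. This proves \eqref{tail}.

For $Q\in\cS$ define
\[
k(Q)=\big\lceil 8e^{m(Q)}/\av w_Q\big\rceil .
\]
By \eqref{mQ},
\begin{equation}\label{kQ}
\frac{8e^{m(Q)}}{k(Q)}\le\av w_Q\le\frac{9e^{m(Q)}}{k(Q)},
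\end{equation}
and then \eqref{tail} gives
\begin{equation}\label{threequarters}
w\big(Q\cap G_{m(Q),k(Q)}\big)\ge\tfrac34\,w(Q).
\end{equation}
For $P\in\cP$ define
\[
\mu(P)=\min\big\{i\ge1:\ w(P\cap G_{m(P),i})\ge\tfrac12w(P)\big\}.
\]
This is finite by \eqref{threequarters}. Call a cube $Q\in\cS$ \emph{regular} if $k(Q)\ge\mu(\pi(Q))$, and \emph{exceptional} otherwise.

\begin{lemma}\label{structure}
With these definitions the following hold.
\begin{enumerate}
\item[(i)] If $Q$ is regular and $P=\pi(Q)$, then $\av w_Q\le9e^{m(P)}/\mu(P)$.
\item[(ii)] For every integer $i\ge1$,
\[
\sum_{P\in\cP:\ \mu(P)\le i}w(P)\le6e^i\|w\|_1 .
\]
\item[(iii)] For every integer $k\ge1$,
\[
\sum_{Q\ \mathrm{exceptional}:\ k(Q)=k}w(Q)\le\frac{90}\eta\,\|w\|_1 .
\]
\end{enumerate}
\end{lemma}

The essential point is that the bound in (iii) does not depend on $k$. The counting argument used for (ii) would give only a bound of order $e^k$.

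\begin{proof}
Part (i) follows from \eqref{kQ}.

For (ii), a cube $P\in\cP_m$ with $\mu(P)\le i$ satisfies $w(P)\le2w(P\cap G_{m,i})$. The cubes of $\cP_m$ are disjoint, so the sum is at most $2\sum_mw(G_{m,i})$. By \eqref{interval} this is at most $6e^i\|w\|_1$.

We turn to (iii). Let $\cF_m$ be the $\sigma$-algebra of measurable sets $B\subset\R^d$ such that every $R\in\cS$ with $m(R)\ge m$ is either contained in $B$ or disjoint from $B$. Clearly $\cF_m\subset\cF_{m+1}$. Since any two cubes of $\cS$ are nested or disjoint, we have two further facts.
\begin{itemize}
\item If $m(Q)=m$, then $Q\in\cF_{m+1}$. This is because a cube $R\in\cS$ with $m(R)>m$ cannot contain $Q$.
\item Each $P\in\cP_m$ is an atom of $\cF_m$. Indeed, every $R\in\cS$ strictly containing $P$ has $m(R)<m$, so $P\in\cF_m$. By definition, every set in $\cF_m$ contains $P$ or is disjoint from it.
\end{itemize}
Let $\E_m$ be the conditional expectation onto $\cF_m$ with respect to the finite measure $w\,dx$. Fix $k$ and put
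\[
g_m=\one_{G_{m,k}},\qquad D_m=\E_{m+1}g_m-\E_mg_m .
\]

We first show that
\begin{equation}\label{energy}
\sum_{m\in\Z}\|D_m\|_{L^2(w)}^2\le5\|w\|_1 .
\end{equation}
Let $a_m=\|\E_mg_m\|^2_{L^2(w)}$, so that $0\le a_m\le\|w\|_1$. By orthogonality, and since $0\le g_m\le1$,
\begin{align*}
\|D_m\|^2_{L^2(w)}&=\|\E_{m+1}g_m\|^2_{L^2(w)}-a_m\\
&=a_{m+1}-a_m+\int\E_{m+1}(g_m-g_{m+1})\;\E_{m+1}(g_m+g_{m+1})\;w\\
&\le a_{m+1}-a_m+2\int|g_m-g_{m+1}|\,w .
\end{align*}
By \eqref{interval}, $\sum_m|g_m-g_{m+1}|\le2$ pointwise. The sum of $a_{m+1}-a_m$ over any finite interval of integers is at most $\|w\|_1$. This proves \eqref{energy}.

Now let $\cG_m$ be the family of exceptional cubes with $m(Q)=m$ and $k(Q)=k$. Take $Q\in\cG_m$ and $P=\pi(Q)$. Since $k<\mu(P)$, we have $w(P\cap G_{m,k})<\frac12w(P)$. The two facts above and \eqref{threequarters} give
\[
\frac1{w(Q)}\int_QD_m\,w=\frac{w(Q\cap G_{m,k})}{w(Q)}-\frac{w(P\cap G_{m,k})}{w(P)}\ge\frac34-\frac12=\frac14 .
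\]
By Cauchy--Schwarz, $w(Q)\le16\int_QD_m^2\,w$. Summing over the maximal cubes of $\cG_m$ gives $w(\bigcup\cG_m)\le16\|D_m\|^2_{L^2(w)}$. By \eqref{kQ} and \eqref{pack},
\[
\sum_{Q\in\cG_m}w(Q)\le\frac9{8\eta}\,w\Big(\bigcup\cG_m\Big)\le\frac{18}\eta\,\|D_m\|^2_{L^2(w)} .
\]
Summing over $m$ and using \eqref{energy} proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thmB}}

\begin{proposition}\label{key}
There is an absolute constant $C_0$ with the following property. Let $\cS$ be a finite $\eta$-sparse family and put $K=C_0/\eta$. Then for every bounded integrable weight $w$ and every locally integrable $f\ge0$,
\begin{equation}\label{keyineq}
\sum_{Q\in\cS:\ \av f_Q\le1}\av f_Q\,w(Q)\le K\Big(\|w\|_1+\int f\,M_*w\Big).
\end{equation}
\end{proposition}

\begin{proof}
After discarding cubes, we may assume that $0<\av f_Q\le1$ and $w(Q)>0$ for all $Q\in\cS$. We use the notation of Section \ref{sec:structure}. Define the integer $j(Q)\ge1$ by
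\[
4^{-j(Q)}<\av f_Q\le4^{1-j(Q)} .
\]
Put $\cS(P,j)=\{Q\in\cS:\pi(Q)=P,\ j(Q)=j\}$. By \eqref{pack},
\begin{equation}\label{fpack}
\sum_{Q\in\cS(P,j)}\int_Qf\le\frac4\eta\int_Pf .
\end{equation}

Every $Q\in\cS$ belongs to at least one of the following four classes:
\begin{enumerate}
\item $k(Q)>j(Q)^2$;
\item $Q$ is regular and $j(Q)\le\mu(\pi(Q))$;
\item $k(Q)\le j(Q)^2$ and $j(Q)>\mu(\pi(Q))$;
\item $k(Q)\le j(Q)^2$ and $Q$ is exceptional.
\end{enumerate}
Let $\Sigma_1,\dots,\Sigma_4$ be the sums of $\av f_Qw(Q)=\av w_Q\int_Qf$ over these classes. Below, $C$ denotes absolute constants.

\emph{Class 1.} For a cube of this class in $\cS(P,j)$, \eqref{kQ} gives $\av w_Q\le9e^{m(P)}/j^2$. By \eqref{fpack} and \eqref{geom},
\[
\Sigma_1\le\sum_{P\in\cP}\sum_{j\ge1}\frac{9e^{m(P)}}{j^2}\cdot\frac4\eta\int_Pf\le\frac C\eta\int f\,M_*w .
\]

\emph{Class 2.} By Lemma \ref{structure}(i), \eqref{fpack} and \eqref{geom},
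\[
\Sigma_2\le\sum_{P\in\cP}\sum_{j=1}^{\mu(P)}\frac{9e^{m(P)}}{\mu(P)}\cdot\frac4\eta\int_Pf
=\frac{36}\eta\sum_{P\in\cP}e^{m(P)}\int_Pf\le\frac C\eta\int f\,M_*w .
\]

\emph{Class 3.} By \eqref{mQ} and \eqref{kQ}, the cubes of this class in $\cS(P,j)$ satisfy $e^{m(P)}/j^2\le\av w_Q\le e^{m(P)}$. By \eqref{pack}, the sum of $w(Q)$ over them is at most $\eta^{-1}j^2w(P)$. Lemma \ref{structure}(ii) then gives
\[
\Sigma_3\le\sum_{j\ge1}4^{1-j}\,\frac{j^2}\eta\sum_{P:\ \mu(P)\le j}w(P)
\le\frac{24}\eta\sum_{j\ge1}j^2\Big(\frac e4\Big)^j\|w\|_1\le\frac C\eta\|w\|_1 .
\]

\emph{Class 4.} By Lemma \ref{structure}(iii),
\[
\Sigma_4\le\sum_{j\ge1}4^{1-j}\sum_{k=1}^{j^2}\ \sum_{\substack{Q\ \mathrm{exceptional}\\ k(Q)=k}}w(Q)
\le\frac{90}\eta\sum_{j\ge1}j^24^{1-j}\,\|w\|_1\le\frac C\eta\|w\|_1 .
\]
Adding the four estimates proves \eqref{keyineq}.
\end{proof}

\begin{theorem}\label{thmS}
Let $\cS$ be an $\eta$-sparse family, and let $K=C_0/\eta$ be as in Proposition \ref{key}. For every weight $w$ and every nonnegative $f\in L^1$:
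\begin{enumerate}
\item[(a)] $w\{A_\cS f>2K\}\le2\int f\,M_*w$;
\item[(b)] $A_\cS f\le KM_*f+h$ for some $h\ge0$ with $\|h\|_1\le K\|f\|_1$;
\item[(c)] $w\{A_\cS f>3KM_*w\}\le2\|f\|_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By monotone convergence and the monotonicity of $M_*$, we may assume that $\cS$ is finite and that $w$ is bounded and integrable. Let $\Omega$ be the union of the cubes $Q\in\cS$ with $\av f_Q>1$. Each such cube satisfies $w(Q)\le\av w_Q\int_Qf\le\int_Qf\,M_*w$. Summing over the maximal ones gives $w(\Omega)\le\int f\,M_*w$.

Let $u=w\one_{\{A_\cS f>2K\}\setminus\Omega}$. Proposition \ref{key}, applied to $u$, gives
\[
2K\|u\|_1\le\int(A_\cS f)\,u=\sum_{Q\in\cS:\ \av f_Q\le1}\av f_Q\,u(Q)\le K\|u\|_1+K\int f\,M_*w .
\]
Hence $\|u\|_1\le\int f\,M_*w$, and (a) follows.

(b) Suppose first that $\cS$ is finite and $f$ is bounded. Let $F=\{A_\cS f>KM_*f\}$, a set of finite measure. Apply Proposition \ref{key} to the function $\one_F$ and the weight $f$. This gives
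\[
\int_FA_\cS f=\sum_{Q\in\cS}\av{\one_F}_Q\int_Qf\le K\|f\|_1+K\int_FM_*f .
\]
All the terms are finite, so $\int(A_\cS f-KM_*f)_+\le K\|f\|_1$.

In general, take finite families $\cS_n\uparrow\cS$ and put $f_n=\min(f,n)$. The functions $(A_{\cS_n}f_n-KM_*f)_+$ increase with $n$. Their integrals are at most $K\|f\|_1$, because $M_*f\ge M_*f_n$. Their limit is the required $h$.

(c) We may assume that $\cS$ is finite. Let $u$ be any bounded integrable function with
\[
0\le u\le w\one_{\{A_\cS f>3KM_*w\}}.
\]
It suffices to show that $\|u\|_1\le2\|f\|_1$. Let $\Omega'$ be the union of the cubes $Q\in\cS$ with $\av f_Q>\av u_Q$. Summing over the maximal ones gives $u(\Omega')\le\|f\|_1$.

By (b), $A_\cS u\le KM_*u+h$ with $\|h\|_1\le K\|u\|_1$. On $\{u>0\}\setminus\Omega'$ we have
\[
A_\cS u\ge A_\cS f>3KM_*w\ge3KM_*u .
\]
So $h\ge2KM_*u\ge2Ku$ almost everywhere on this set. Therefore
\[
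\|u\|_1\le\|f\|_1+\frac{\|h\|_1}{2K}\le\|f\|_1+\frac12\|u\|_1 ,
\]
which proves (c).
\end{proof}

Theorem \ref{thmB} follows from Theorems \ref{sparse} and \ref{thmS} by rescaling $f$ and summing over the $3^d$ sparse families. Up to the value of the constant, part (c) can also be deduced from part (a) by the transference principle of Rivera-R\'\i os \cite{RR}.

\section{Lower bounds}

We normalize $Hf(x)=\mathrm{p.v.}\int f(y)(x-y)^{-1}\,dy$. All functions in this section are step functions, and we ignore finite sets of points.

\subsection{The construction}
Fix an integer $N\ge2$, and put
\[
\delta_n=(3N)^{-n},\qquad \alpha=\frac{3N}{N+2}\in(1,3).
\]
An \emph{$n$-cell} is an interval $[q\delta_n,(q+1)\delta_n)$ with $q\in\Z$. Each $n$-cell $J$ is the union of $3N$ cells of the next generation. Call the middle $N$ of them the \emph{children} of $J$. Let $I^-(J)$ and $I^+(J)$ be the $(n+1)$-cells immediately to the left and to the right of the block of children. The children and $I^\pm(J)$ together form an interval $J^\circ$, and
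\begin{equation}\label{gap}
\operatorname{dist}(J^\circ,\R\setminus J)=(N-1)\delta_{n+1}\ge\delta_n/6 .
\end{equation}

Let $\cJ_0=\{[0,1)\}$, and let $\cJ_{n+1}$ consist of the children of the cells in $\cJ_n$. Set
\[
E=\bigcup_{J\in\cJ_N}J,\qquad V=\bigcup_{n=0}^{N-1}\bigcup_{J\in\cJ_n}\big(I^-(J)\cup I^+(J)\big).
\]
All the intervals in these two unions are pairwise disjoint. Define
\begin{align*}
w&=\alpha^N\one_E+\sum_{n=0}^{N-1}\alpha^{n+1}\sum_{J\in\cJ_n}\big(\one_{I^-(J)}+\one_{I^+(J)}\big),\\
f&=\sum_{n=0}^{N-1}\sum_{J\in\cJ_n}f_J,\qquad\text{where } f_J=\one_{I^-(J)}-\one_{I^+(J)} .
\end{align*}
Then $|f|=\one_V$, $w\le3^N$ everywhere, and $w\ge1$ on $V$. Downward induction on $n$ gives
\begin{equation}\label{mass}
w(J)=\alpha^n\delta_n=(N+2)^{-n}\qquad(J\in\cJ_n,\ 0\le n\le N).
\end{equation}
In particular,
\begin{equation}\label{masses}
\|w\|_1=1,\qquad e^{-2}\le w(E)=(1+2/N)^{-N}\le\tfrac13,\qquad w(V)\ge\tfrac23 .
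\end{equation}

\begin{lemma}\label{maxlemma}
On $V$ we have $Mw\le13w$ and $M_Xw\le14L_Nw$, where $L_N=3^N\varphi_X(3^{-N})$.
\end{lemma}

\begin{proof}
Let $x\in I^\pm(J)$ with $J\in\cJ_{n-1}$ and $1\le n\le N$. Then $w(x)=\alpha^n$, and $x$ lies in no cell of $\cJ_n$. Let $R$ be an interval containing $x$.

Outside the cells of $\cJ_n$ we have $w\le\alpha^n$. Together with \eqref{mass}, this shows that the average of $w$ over any $n$-cell is at most $\alpha^n$. If $|R|\ge\delta_n/6$, it follows that $w(R)\le\alpha^n(|R|+2\delta_n)\le13\alpha^n|R|$.

The set $\{w>\alpha^n\}$ is contained in $\bigcup_{J'\in\cJ_n}(J')^\circ$. If $|R|<\delta_n/6$, then $R$ misses this set by \eqref{gap}, and so $\av w_R\le\alpha^n$. This proves the first claim.

The triangle inequality in $X$ gives $\varphi_X(t)\le\lceil3^Nt\rceil\,\varphi_X(3^{-N})\le L_N(3^{-N}+t)$. We have $w=\int_0^{3^N}\one_{\{w>s\}}\,ds$, and this integral is a finite sum. Hence
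\[
\|w\|_{X,R}\le\int_0^{3^N}\varphi_X\Big(\frac{|R\cap\{w>s\}|}{|R|}\Big)\,ds\le L_N\big(1+\av w_R\big)\le14L_N\,w(x).\qedhere
\]
\end{proof}

\begin{lemma}\label{Hf}
$w\{x\in E:Hf(x)>\log N-43\}\ge\frac1{10}$.
\end{lemma}

\begin{proof}
For $x\in E$, let $J_n(x)$ be the cell of $\cJ_n$ containing $x$. For $0\le n<N$, let $s_n(x)\in\{1,\dots,N\}$ be the position of $J_{n+1}(x)$ among the children of $J_n(x)$, counted from the left.

Let $J=J_n(x)$ with $n<N$. For $y\in I^-(J)$ we have $0<x-y\le(s_n(x)+1)\delta_{n+1}$. The term $-\one_{I^+(J)}$ contributes a positive amount to $Hf_J(x)$. Hence
\[
Hf_{J_n(x)}(x)\ge\frac1{s_n(x)+1}.
\]

Any other $J\in\cJ_n$ is a translate of $J_n(x)$ by $\pm q\delta_n$, with $q\ge1$ an integer. By \eqref{gap}, $\operatorname{dist}(x,J^\circ)\ge q\delta_n/6$. Since $I^+(J)=I^-(J)+\tau$ with $0<\tau\le\delta_n$,
\[
|Hf_J(x)|\le\int_{I^-(J)}\frac{\tau\,dy}{|x-y|\,|x-y-\tau|}\le\frac{36\,\delta_{n+1}}{q^2\delta_n}=\frac{12}{Nq^2}.
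\]
The sum of these errors over both signs, all $q\ge1$ and all $n<N$ is at most $4\pi^2<40$. Thus
\[
Hf\ge Z-40\quad\text{on }E,\qquad\text{where }Z=\sum_{n=0}^{N-1}\frac1{s_n+1}.
\]

The weight $w$ is constant on $E$. So under the probability measure $w\one_E\,dx/w(E)$, the variables $s_n$ are independent and uniform on $\{1,\dots,N\}$. The mean of $Z$ is $\sum_{s=1}^N(s+1)^{-1}\ge\log N-1$, and its variance is at most $\sum_{s=1}^N(s+1)^{-2}\le1$. By Chebyshev's inequality, $Z>\log N-3$ with probability at least $\frac34$. Finally, $\frac34w(E)\ge\frac34e^{-2}>\frac1{10}$.
\end{proof}

\begin{lemma}\label{Hw}
$w\{x\in V:|Hw(x)|\ge(\log N-157)\,w(x)\}\ge\frac16$.
\end{lemma}

\begin{proof}
Let $J\in\cJ_n$ with $n<N$. Let $x$ lie in the right half of $I^+(J)$, and let $x'\in I^-(J)$ be its reflection in the center of $J$. Put $a=\alpha^{n+1}=w(x)=w(x')$.

The intervals $I^\pm(J)$ contribute nonnegative amounts to $H(w\one_J)(x)$. The $s$-th child of $J$ from the right has mass $a\delta_{n+1}$, and it lies to the left of $x$ within distance $(s+1)\delta_{n+1}$. Since $w\one_J$ is symmetric about the center of $J$, we obtain
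\[
-H(w\one_J)(x')=H(w\one_J)(x)\ge a\sum_{s=1}^N\frac1{s+1}\ge a(\log N-1).
\]

For the rest of the weight we use the standard bound $\int_{|y-z|\ge r}|y-z|^{-2}w(y)\,dy\le4Mw(z)/r$, with $r=\delta_n/6$. By \eqref{gap} and Lemma \ref{maxlemma},
\begin{align*}
\big|H(w\one_{\R\setminus J})(x)-H(w\one_{\R\setminus J})(x')\big|
&\le\frac{\delta_n}2\int_{\R\setminus J}\Big(\frac1{|x-y|^2}+\frac1{|x'-y|^2}\Big)w(y)\,dy\\
&\le12\big(Mw(x)+Mw(x')\big)\le312\,a .
\end{align*}
Hence $Hw(x)-Hw(x')\ge2a(\log N-157)$. So the desired inequality holds at one or both of $x$ and $x'$. It therefore holds on at least a quarter of $I^-(J)\cup I^+(J)$, where $w$ is constant. Summing over $J$ gives a set of $w$-measure at least $w(V)/4\ge\frac16$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
The upper bounds follow from Theorem \ref{thmB} and \eqref{compare}.

For the lower bounds, fix an integer $N_0$ with $\log N_0>314$, and let $N\ge N_0$. Test \eqref{primal} with the function $f$, the weight $w\one_E=\alpha^N\one_E$, and $\lambda=\frac12\log N$. By Lemmas \ref{Hf} and \ref{maxlemma},
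\[
\frac{\log N}{20}\le C_1(X)\int_VM_Xw\le14L_N\,C_1(X).
\]
By homogeneity, the weight $\one_E$ gives the same conclusion, and $|f|=\one_V$ is also an indicator.

Next, test \eqref{dual} with $w$ as both the function and the weight. By Lemmas \ref{Hw} and \ref{maxlemma}, the inequality $|Hw|>\frac{\log N}{28L_N}M_Xw$ holds on a set of $w$-measure at least $\frac16$. Since $\|w\|_1=1$, we get $C_2(X)\ge\log N/(168L_N)$. Therefore
\begin{equation}\label{lower}
C_i(X)\ge\frac{\log N}{280\,L_N}\qquad(i=1,2,\ N\ge N_0).
\end{equation}

Given $0<t\le1$, take $N=N_0+\lceil\log(1/t)/\log3\rceil$. Then $3^{-N}\le t$ and $3^N\le3^{N_0+1}/t$, so $L_N\le3^{N_0+1}\varphi_X(t)/t$. Also $\ell(t)\le\log(2N)\le2\log N$. Now \eqref{lower} gives $C_i(X)\ge c\,t\ell(t)/\varphi_X(t)$ with an absolute constant $c>0$. Taking the supremum over $t$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thmA}}
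Let $X$ be the Orlicz space $L^\Phi(0,1)$ with the Luxemburg norm. Then $M_X=M_\Phi$ and $\varphi_X(t)=1/\Phi^{-1}(1/t)$. Substituting $t=1/\Phi(s)$ gives
\[
\kappa(X)=\sup_{s\ge\Phi^{-1}(1)}\frac{s\,\ell(1/\Phi(s))}{\Phi(s)} .
\]
By Theorem \ref{thmC}, each of (b) and (c) is equivalent to $\kappa(X)<\infty$. By Theorem \ref{thmB} and \eqref{compare}, $\kappa(X)<\infty$ implies (d), and (d) contains (b). It remains to show that (a) is equivalent to $\kappa(X)<\infty$.

Suppose that $\kappa(X)<\infty$. By convexity, $\Phi(s)\ge cs$ for some $c>0$ and all large $s$. So $\ell(1/\Phi(s))\ge\frac12\log\log s$ for large $s$. Hence $\Phi(s)\ge s\log\log s/(2\kappa(X))$ for large $s$, which gives (a).

Conversely, suppose that $\Phi(s)\ge cs\log\log s$ for large $s$. Since $t\ell(t)$ increases, for large $s$ we have
\[
\frac{s\,\ell(1/\Phi(s))}{\Phi(s)}\le\frac{\log\log(e^e\,cs\log\log s)}{c\log\log s},
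\]
and the right side tends to $1/c$. The left side is at most $s$ for every $s\ge\Phi^{-1}(1)$, because $t\ell(t)\le1$. Thus $\kappa(X)<\infty$. \qed

\section{Comparison with other maximal operators}

\begin{remark}
We have $M_*w\lesssim M_\Psi w$ by \eqref{compare}, but the reverse inequality fails. For small $c>0$, let
\[
w(x)=\frac{\one_{(0,c)}(x)}{x\,\log(1/x)\,(\log\log(1/x))^2}.
\]
This function decreases on $(0,c)$, so $w(F)\le1/\log\log(1/|F|)$ whenever $0<|F|\le c$. Hence $M_*w$ is finite outside $[0,c]$. On the other hand, $\int_0^c\Psi(w/\lambda)=\infty$ for every $\lambda>0$, so $M_\Psi w\equiv\infty$. Thus \eqref{B1} is strictly stronger than the conjectured $L\log\log L$ bound.
\end{remark}

\begin{remark}\label{entropy}
Let $\rho_w(Q)=w(Q)^{-1}\int_QM(w\one_Q)\ge1$. Rahm \cite{Ra} proved the analogue of \eqref{primal} for the maximal function
\[
\sup_{Q\ni x}\ \av w_Q\,\log\big(e+\rho_w(Q)\big)\,\varepsilon\big(\rho_w(Q)\big),
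\]
where $\varepsilon\ge1$ is increasing and $\sum_k1/\varepsilon(2^{2^k})<\infty$. It is shown in \cite{RR} that the borderline operators of \cite{Ra} and \cite{DLR} are incomparable. Theorem \ref{thmB} improves both results. In Rahm's theorem one may take $\varepsilon\equiv1$, because
\[
\|w\|_{*,Q}\le C_d\,\av w_Q\log\big(e+\rho_w(Q)\big).
\]
To see this, let $F\subset Q$ with $w(F)>0$, and put $t=|F|/|Q|$ and $\theta=w(F)/w(Q)\le1$. Stein's inequality \cite{St} states that $\|w\|_{L\log L,Q}\le C_d\,\rho_w(Q)\av w_Q$. With \eqref{holder} for $X=L\log L$, it gives $\theta\log(e^e/t)\le C\rho_w(Q)$ for a dimensional constant $C\ge1$. Therefore
\[
\theta\,\ell(t)\le\theta\log\big(C\rho_w(Q)/\theta\big)\le1+\log\big(C\rho_w(Q)\big).
\]
Multiplying by $\av w_Q$ and taking the supremum over $F$ proves the claim.
\end{remark}

\end{document}
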